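# Optimal strong Gaussian approximation for functional time series

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to logarithmic factors, how closely the partial sums of a weakly dependent time series in a Hilbert space can be coupled with a Gaussian random walk. With $p$ moments and long-run covariance eigenvalues of order $j^{-b}$, the optimal error is $n^{\kappa+o(1)}$, where $\kappa=(p+2b-4)/(2bp-4)$. This is new even for independent data, and it gives the optimal rate in the Rice–Shum invariance principle for cross-covariance operators. The main tool is a dimension-free theorem: a sum of $n$ independent bounded vectors can be coupled with a Gaussian vector so that the error is $O(\log n)$ in each direction. The same tool gives a Komlós–Major–Tusnády theorem with polylogarithmic error for the empirical distribution function of any law on $\mathbb R^d$.

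## 1. Introduction

Rice and Shum [19] base their tests for the cross-covariance operator on an invariance principle. The partial sums of a Hilbert-space-valued series $(X_t)$ are coupled with those of an i.i.d. Gaussian sequence $(Z_t)$ so that

$$\Delta_n=\max_{k\le n}\Big|\sum_{t\le k}(X_t-Z_t)\Big|$$

is $o_P(\sqrt n)$; see also [1, 11]. The true size of $\Delta_n$ measures the accuracy of this Gaussian model. It governs, for example, how short a window can be used in a change-point scan calibrated by the coupling.

In fixed dimension with $p$ moments, the optimal order is $n^{1/p}$. This is due to Komlós, Major and Tusnády [14] for i.i.d. scalars, and to Berkes, Liu and Wu [2] and Karmakar and Wu [13] under dependence. To our knowledge, the best results in high or infinite dimension are the following.

* Götze and Zaitsev [10] treat i.i.d. vectors in Hilbert space. Their upper and lower bounds match when the eigenvalues are barely summable (see also [21]). For eigenvalues $j^{-b}$, their lower bound $n^{1/(2b)}$ and their upper bounds differ by a power of $n$.
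* Lu, Wu, Xiao and Xu [15] treat geometrically $\beta$-mixing series. Their exponent exceeds $1/3$ for all $p$ and $b$.
* In $\mathbb R^d$, Mies and Steland [17] obtain $\sqrt{n\log n}\,(d/n)^{\theta}$. Here $\theta=(p-2)/(4p)$ for independent vectors, and $\theta\le(p-2)/(6p-4)$ for time series. Zaitsev's bound, quoted there, is optimal in $n$. However, it loses a factor larger than $d^{15/2}$ and needs well-conditioned covariances. Mies and Steland ask for a result that combines the optimal rate in $n$ with good dependence on $d$.

We obtain $\theta=(p-2)/(2p)$, which is optimal, and we close the gap in Hilbert space up to logarithms. For example, take i.i.d. data with $p=4$ and $b=2$. The general upper bound in [10] has exponent about $0.49$, and projection combined with [17] gives $2/5$. The known lower bound has exponent $1/4$. We show that the correct exponent is $1/3$.

## 2. Results

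Throughout, $H$ is a separable real Hilbert space with norm $|\cdot|$. We write $\|\xi\|_q=(\mathbb E|\xi|^q)^{1/q}$ and

$$L=\log(en).$$

Couplings are constructed on an extension of the probability space.

### Functional time series

Let $(\epsilon_t)_{t\in\mathbb Z}$ be i.i.d., and let $X_t=g(\epsilon_t,\epsilon_{t-1},\dots)$ take values in $H$. Put $X_t^m=\mathbb E[X_t\mid \epsilon_{t-m+1},\dots,\epsilon_t]$. For some $p>2$ and $\alpha>1$, assume

$$\mathbb EX_0=0,\qquad \|X_0\|_p\le1,\qquad \|X_0-X_0^m\|_p\le m^{-\alpha}\quad(m\ge1).\tag{A}$$

After centering and rescaling, the approximability condition of [19] implies (A), by the conditional Jensen inequality.

The long-run covariance $\Gamma=\sum_{h\in\mathbb Z}\mathbb E[X_0\otimes X_h]$ converges in trace norm. Let $\lambda_1\ge\lambda_2\ge\cdots$ be its eigenvalues, and define

$$\rho_n=\min_{1\le d\le n}\Big\{n^{1/p}d^{1/2-1/p}+\Big(n\sum_{j>d}\lambda_j\Big)^{1/2}\Big\}.$$

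If $\lambda_j=O(j^{-b})$ with $b>1$, the choice $d=\lceil n^{(p-2)/(bp-2)}\rceil$ gives $\rho_n=O(n^\kappa)$, where

$$\kappa=\frac{p+2b-4}{2(bp-2)}.$$

**Theorem 1 (upper bound).** Assume (A) with $\alpha>1$ and $2<p\le4\alpha$. For every $n$ there are i.i.d. $N(0,\Gamma)$ vectors $Z_1,\dots,Z_n$ such that

$$\|\Delta_n\|_2\le C_{p,\alpha}\,L^4\rho_n .$$

If $\lambda_j=O(j^{-b})$, there is a single i.i.d. $N(0,\Gamma)$ sequence for which $\Delta_n=o(n^\kappa\log^5n)$ almost surely.

The condition $p\le 4\alpha$ is automatic when $p\le4$. It is also no restriction for independent or geometrically approximable data. No lower bound on the eigenvalues is needed. For $H=\mathbb R^d$ with $d\le n$, the bound is at most $CL^4\sqrt n\,(d/n)^{1/2-1/p}$.

**Theorem 2 (lower bound).** Let $H$ be infinite-dimensional and let $p>2$.

(a) Let $\lambda_1\ge\lambda_2\ge\dots\ge0$ be any sequence with $\sum_j\lambda_j\le1$, and suppose $n^{1-2/p}\lambda_1\ge1$. There are centered i.i.d. vectors with $\|X_t\|_p\le1$, whose $j$th covariance eigenvalue is at most $\lambda_j$ for every $j$, such that every coupling satisfies $\mathbb E\Delta_n\ge c\rho_n$. Here $\rho_n$ is computed from $(\lambda_j)$, and $c>0$ is absolute.

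(b) For each $b>1$ there is a centered i.i.d. sequence, with $\|X_t\|_p\le1$ and eigenvalues proportional to $j^{-b}$, such that $\mathbb P(\Delta_n\ge n^{\kappa-\varepsilon})\to1$ for every $\varepsilon>0$ and every choice of couplings.

Thus, for every eigenvalue envelope, $\rho_n$ is the worst-case rate up to a factor $L^4$.

**Corollary 3 (cross-covariance).** Let $U_t,V_t$ be $L^2[0,1]$-valued series driven by the same innovations, and let $\alpha>1$ and $2<p\le4\alpha$. Suppose that, after centering and rescaling, both series satisfy (A) with $2p$ in place of $p$. Put

$$\xi_t=(U_t-\mathbb EU_t)\otimes(V_t-\mathbb EV_t),\qquad \hat C(x)=\frac1n\sum_{t\le nx}(U_t-\bar U)\otimes(V_t-\bar V),$$

where $\bar U,\bar V$ are the sample means. Let $\Gamma$ be the long-run covariance of $(\xi_t)$. There are Brownian motions $W_n$ in $L^2([0,1]^2)$ with covariance $\Gamma$ such that

$$\sup_{0\le x\le1}\Big|\sqrt n\Big(\hat C(x)-\frac{\lfloor nx\rfloor}n\mathbb E\xi_0\Big)-W_n(x)\Big|=O_P\big(n^{-1/2}L^4\rho_n\big).$$

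The rate is optimal up to logarithms, in the sense of Theorem 2.

Theorem 2.1 of [19] gives $o_P(1)$ here. With eight moments and $\lambda_j=O(j^{-2})$, for example, we obtain $O_P(n^{-1/6}\log^4n)$ under their dependence condition.

### The dimension-free coupling

A *Gaussian copy* of a finite family of centered random vectors is a centered, jointly Gaussian family with the same covariances and cross-covariances.

**Theorem 4.** Let $\eta_0,\dots,\eta_n$ be independent. Let $X_i=f_i(\eta_{i-1},\eta_i)$, $1\le i\le n$, be centered vectors in $H$ with $|X_i|\le1$. (This includes independent $X_i$.) The following hold with an absolute constant $C$.

(a) There is a Gaussian copy $G$ of $S=\sum_iX_i$ such that

$$\|\langle u,S-G\rangle\|_q\le CqL|u|\qquad\text{for all }u\in H,\ q\ge2 .$$

(b) There is a Gaussian copy $(Z_i)$ of $(X_i)$ such that

$$\Big\|\Big\langle u,\sum_{i\le k}(X_i-Z_i)\Big\rangle\Big\|_q\le CqL^2|u|\qquad\text{for all }u\in H,\ q\ge2,\ k\le n .$$

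If $\dim H=d<\infty$, this coupling satisfies $\|\Delta_n\|_q\le C\sqrt d\,L^2(q+L)$.

One coupling serves all directions. In particular, in $\mathbb R^d$ part (a) gives an error $O(L\log 2d)$ in the maximum norm. For independent summands bounded in Euclidean norm, Gaussian couplings of Yurinskii type give $n^{1/3}$ up to logarithms; see [4].

**Theorem 5.** Let $U_1,\dots,U_n$ be i.i.d. in $\mathbb R^d$ with an arbitrary distribution function $F$. There are i.i.d. centered Gaussian processes $\beta_i$ with covariance $F(x\wedge y)-F(x)F(y)$ such that, for all $q\ge2$,

$$\Big\|\max_{k\le n}\sup_{x\in\mathbb R^d}\Big|\sum_{i\le k}\big(1\{U_i\le x\}-F(x)-\beta_i(x)\big)\Big|\,\Big\|_q\le C_dL^{d+2}(q+L).$$

For $k=n$ alone, there is a coupling with bound $C_dL^{d+1}(q+L)$.

Polylogarithmic errors were known for $d=1$ [14], and for the uniform law with $d=2$ and $k=n$ [20]. The best general sequential bound we know of is $n^{1/3}$ up to logarithms, due to Dedecker, Merlevède and Rio [5].

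**Scope and credit.** We do not claim that the powers of $L$ are sharp. If $p>4\alpha$, Theorem 1 applies with $4\alpha$ in place of $p$, and we do not claim optimality in that range.

The coupling uses the martingale method of Eldan, Mikulincer and Zhai [7], who bounded $\mathbb E|S-G|^2$. Fang and Koike [8] obtained directional coupling bounds for log-concave laws. Conditioning on alternate blocks comes from [2], and the dyadic factorization is standard in discrepancy theory [16]. The key step here is the directional estimate of Lemma 6. It lets us couple an entire path as one vector, at no cost for the added dimensions.

## 3. Proof of Theorem 4

We use Doob's inequality and four other standard facts. In each, $q\ge2$.

**(P)** For independent centered $\xi_i$ in $H$ with $|\xi_i|\le a$, we have [18, Theorem 4.1]

$$\Big\|\max_k\Big|\sum_{i\le k}\xi_i\Big|\,\Big\|_q\le C\sqrt q\,\Big(\sum_i\mathbb E|\xi_i|^2\Big)^{1/2}+Cqa.$$

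**(B)** A continuous $L^2$-bounded real martingale $N$ with $N_0=0$ satisfies $\|N_\infty\|_q\le C\sqrt q\,\|\langle N\rangle_\infty\|_{q/2}^{1/2}$ [3].

**(M)** If $\|\xi_i\|_q\le aq$ for all $q\geq 2$ and $i\le K$, then $\|\max_{i\le K}|\xi_i|\|_q\le ea(q+\log K)$. To see this, bound the maximum by the sum at exponent $q+\log K$.

**(T)** Let $(\xi',\zeta')$ take values in Polish spaces, and let $\xi$ have the law of $\xi'$. There is a function $\zeta$ of $\xi$ and a fresh independent uniform variable such that $(\xi,\zeta)$ has the law of $(\xi',\zeta')$ [12, Theorem 6.10].

### 3.1 Square roots of random matrices

**Lemma 6.** Let $v_1,\dots,v_n$ be random vectors in the unit ball of $\mathbb R^d$. Suppose the odd-indexed vectors are independent, and so are the even-indexed ones. Put $A=\sum_iv_iv_i^\top$ and $\bar A=\mathbb EA$. For every unit vector $u$ and every $q\ge2$,

$$\|(A^{1/2}-\bar A^{1/2})u\|_q\le C\sqrt{qL}.$$

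*Proof.* From $\sqrt a=\pi^{-1}\int_0^\infty a(a+s)^{-1}s^{-1/2}\,ds$ we obtain

$$A^{1/2}-\bar A^{1/2}=\frac1\pi\int_0^\infty K_s\,\frac{ds}{\sqrt s},$$

where

$$K_s=A(A+s)^{-1}-\bar A(\bar A+s)^{-1}=s(A+s)^{-1}(A-\bar A)(\bar A+s)^{-1}.$$

The first expression gives $|K_su|\le1$. The second gives $|K_su|\le|(A-\bar A)z_s|$, where $z_s=(\bar A+s)^{-1}u$ is deterministic and $|z_s|\le1/s$.

The vector $(A-\bar A)z_s$ is the centered sum of the vectors $\langle v_i,z_s\rangle v_i$. These have norm at most $1/s$. Their second moments sum to at most $\phi(s)^2$, where $\phi(s)=|\bar A^{1/2}z_s|$. Applying (P) to each parity class gives

$$\|K_su\|_q\le C\big(\sqrt q\,\phi(s)+q/s\big).$$

Since $\int_0^\infty a(a+s)^{-2}ds\le1$ for $a\ge0$, diagonalizing $\bar A$ shows that $\int_0^\infty\phi^2\le1$. Also $\phi(s)\le\sqrt n/s$. Using Cauchy–Schwarz on $[1,n]$ and the latter bound on $[n,\infty)$,

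$$\int_1^\infty\phi(s)\frac{ds}{\sqrt s}\le\sqrt{\log n}+2 .$$

Now use $|K_su|\le1$ for $s\le q$ and the moment bound for $s>q$. Minkowski's inequality yields

$$\|(A^{1/2}-\bar A^{1/2})u\|_q\le 2\sqrt q+C\sqrt q\,(\sqrt{\log n}+2)+Cq\int_q^\infty s^{-3/2}ds\le C\sqrt{qL}.\qquad\square$$

### 3.2 An embedding

The following is a version of Dubins's splitting construction [6].

**Lemma 7.** Let $\mu$ be a centered, finitely supported law on the unit ball of $\mathbb R^d$, and let $w$ be a real Brownian motion. There are a stopping time $\tau$ and a predictable process $v$ such that

$$|v_t|=1\{0<t\le\tau\},\qquad \int_0^\infty v_t\,dw_t\sim\mu,\qquad \mathbb P(\tau>t)\le2\cdot2^{-t/2}.$$

*Proof.* We construct a martingale $N$ starting at the mean of $\mu$. If $\mu$ is a point mass, stop.

Otherwise write $\mu=\theta\delta_x+(1-\theta)\mu'$, where $x$ is an extreme point of the convex hull of the support and $\mu'(\{x\})=0$. The mean $x'$ of $\mu'$ differs from $x$. Use $w$ to move along the segment $[x,x']$, with unit diffusion coefficient, until an endpoint is reached. By optional stopping, that endpoint is $x$ with probability $\theta$. At $x$, stop. At $x'$, repeat with $\mu'$.

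The procedure ends after finitely many stages, at a time $\tau$ with $N_\tau\sim\mu$. We have $|N_t|\le1$, and $|N_t|^2-t\wedge\tau$ is a martingale. Hence the conditional expectation of $(\tau-t)_+$ given the past at time $t$ is at most $1\{\tau>t\}$. Therefore $2\,\mathbb P(\tau>t+2)\le\mathbb P(\tau>t)$, which gives the tail bound. $\square$

### 3.3 Conditionally independent sums

**Lemma 8.** Let $\zeta$ be a finite-valued random variable. Let $\mu_1,\dots,\mu_n$ be functions of $\zeta$ whose values are centered, finitely supported laws on the unit ball of $\mathbb R^d$. Suppose the odd-indexed $\mu_i$ are independent, and so are the even-indexed ones. Given $\zeta$, let $Y_1,\dots,Y_n$ be independent with laws $\mu_i$.

Then $S=\sum_i Y_i$ has a Gaussian copy $G$, independent of $\zeta$, such that $\|\langle u,S-G\rangle\|_q\le CqL|u|$ for all $u$ and all $q\ge2$.

*Proof.* By (T), we may construct $(\zeta,S,G)$ on any probability space. Take independent real Brownian motions $w_1,\dots,w_n$ and an independent $d$-dimensional Brownian motion $\tilde W$, all independent of $\zeta$. Use their joint filtration, with $\zeta$ known at time $0$.

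Apply Lemma 7 to each pair $(\mu_i,w_i)$, obtaining $v_{i,t}$ and $\tau_i$. Let $V_t$ be the matrix with columns $v_{i,t}$, and put

$$S=\int_0^\infty V_t\,dw_t,\qquad A_t=V_tV_t^\top,\qquad \bar A_t=\mathbb EA_t .$$

Let $\Pi_t$ be the orthogonal projection onto the range of $A_t$, and let $A_t^{-1/2}$ denote the pseudoinverse of $A_t^{1/2}$. Define

$$dW_t=A_t^{-1/2}V_t\,dw_t+(I-\Pi_t)\,d\tilde W_t .$$

By Lévy's characterization, $W$ is a standard Brownian motion in this filtration. In particular it is independent of $\zeta$. Moreover $S=\int_0^\infty A_t^{1/2}dW_t$. Set

$$G=\int_0^\infty\bar A_t^{1/2}\,dW_t .$$

This vector is Gaussian and independent of $\zeta$. By Itô's isometry, its covariance is $\int_0^\infty\bar A_t\,dt=\operatorname{Cov}S$.

Fix a unit vector $u$. Then $\langle u,S-G\rangle$ is the terminal value of a continuous martingale with total quadratic variation

$$Q=\int_0^\infty|(A_t^{1/2}-\bar A_t^{1/2})u|^2dt .$$

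Put $t_0=2\log_2n$. By Lemma 6 and Minkowski's inequality, the integral over $[0,t_0]$ has $L^{q/2}$ norm at most $Ct_0qL$.

Since $\operatorname{tr}A_t=\sum_i1\{0<t\le\tau_i\}$, the remaining integral is at most $2\Theta+2\mathbb E\Theta$, where $\Theta=\sum_i(\tau_i-t_0)_+$. Given $\zeta$, the $\tau_i$ are independent and $\mathbb P(\tau_i>t_0+x\mid\zeta)\le2n^{-1}2^{-x/2}$. Thus

$$\mathbb Ee^{\Theta/4}\le(1+C/n)^n\le e^C,$$

and so $\|\Theta\|_{q/2}\le Cq$. It follows that $\|Q\|_{q/2}\le CqL^2$, and (B) completes the proof. $\square$

### 3.4 Proof of Theorem 4(a)

First suppose that $H=\mathbb R^d$ and that every $\eta_i$ is finite-valued. Set $X_0=X_{n+1}=0$ and $\zeta=(\eta_i)_{i\text{ even}}$. Write $S=S'+S''$, where

$$S'=\mathbb E[S\mid\zeta]=\sum_{i\text{ even}}\mathbb E[X_i+X_{i+1}\mid\eta_i],$$

$$S''=\sum_{i\text{ odd}}\big(X_i+X_{i+1}-\mathbb E[X_i+X_{i+1}\mid\zeta]\big).$$

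Given $\zeta$, the summands of $S''$ are independent, centered and bounded by $4$. The conditional law of the summand with index $i$ depends only on $(\eta_{i-1},\eta_{i+1})$. These laws are therefore independent along $i\equiv1\pmod 4$, and also along $i\equiv3\pmod4$. After reindexing and rescaling, Lemma 8 gives a Gaussian copy $G''$ of $S''$ that is independent of $\zeta$.

The summands of $S'$ are independent, centered and bounded by $2$. Lemma 8, with nonrandom laws, gives a Gaussian copy $G'$ of $S'$. By (T), we may take $G'$ to be a function of $S'$ and a fresh uniform variable. Since $S'$ is a function of $\zeta$, the vectors $G'$ and $G''$ are independent.

Because $S'$ and $S''$ are uncorrelated, $G=G'+G''$ is a Gaussian copy of $S$. The required bound follows from the triangle inequality.

We now remove the finiteness assumptions. Each $f_i$ is measurable with respect to a σ-field generated by countably many rectangles. Hence there are finite σ-fields $\mathcal A_{i,k}\subset\sigma(\eta_i)$, increasing in $k$, and finite-rank orthogonal projections $P_k$ such that

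$$X_{i,k}:=P_k\,\mathbb E[X_i\mid\mathcal A_{i-1,k}\vee\mathcal A_{i,k}]\longrightarrow X_i\quad\text{in }L^2 .$$

The finite case applies to $S_k=\sum_iX_{i,k}$ and gives Gaussian vectors $G_k$. Since $S_k\to S$ in $L^2$, the $G_k$ converge in law to a Gaussian copy of $S$. Indeed, the two components of a Gaussian copy of $(S_k,S)$ are at $L^2$ distance $\|S_k-S\|_2$.

The pairs $(S_k,G_k)$ are therefore tight. By Fatou's lemma, any subsequential weak limit satisfies the bound for all $u$ and $q$. Apply (T) to finish. $\square$

### 3.5 Proof of Theorem 4(b)

Let $\ell=\lceil\log_2n\rceil$, and let $\mathcal D$ be the family of dyadic subintervals of $\{1,\dots,2^\ell\}$. For $i,k\le2^\ell$ define vectors $a_i,c_k\in\{0,1\}^{\mathcal D}$ as follows. The vector $a_i$ marks the intervals containing $i$. The vector $c_k$ marks a partition of $\{1,\dots,k\}$ into at most $\ell+1$ dyadic intervals. Then

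$$\langle a_i,c_k\rangle=1\{i\le k\},\qquad |a_i|^2=\ell+1,\qquad|c_k|^2\le\ell+1.\tag{1}$$

Apply part (a), after rescaling, to the vectors $a_i\otimes X_i\in H^{\mathcal D}$. We obtain a Gaussian copy $(G_I)$ of $(\sum_{i\in I,\,i\le n}X_i)_{I\in\mathcal D}$, with $L^q$ error at most $CqL\sqrt{\ell+1}$ in every unit direction.

Put $Z_i=G_{\{i\}}$. Equality of covariances forces $G_I=\sum_{i\in I,\,i\le n}Z_i$ almost surely. Testing against $c_k\otimes u$ gives the first assertion.

If $\dim H=d$, sum the squares over an orthonormal basis and use Minkowski's inequality in $L^{q/2}$. This gives $\|\sum_{i\le k}(X_i-Z_i)\|_q\le C\sqrt d\,qL^2$. Now apply (M). $\square$

## 4. Proof of Theorem 1

In this section constants depend only on $p$ and $\alpha$. Fix $1\le d\le n$ and put $M=(n/d)^{1/p}\ge1$. Let $m$ be the power of two with $M^2/2<m\le M^2$. Define

$$\delta=\sqrt m\,M^{1-p/2},\qquad r=n^{1/p}d^{1/2-1/p}.$$

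Then

$$r=\sqrt d\,M=\sqrt n\,M^{1-p/2}=\sqrt{n/m}\;\delta.$$

It suffices to construct a coupling with error at most $CL^4r+C(n\sum_{j>d}\lambda_j)^{1/2}$.

**Step 1: martingale approximation.** We use Gordin's decomposition [9]. Let $\mathcal F_t=\sigma(\epsilon_s:s\le t)$ and $\mathcal P_t=\mathbb E[\,\cdot\mid\mathcal F_t]-\mathbb E[\,\cdot\mid\mathcal F_{t-1}]$. Put

$$h_t=\sum_{j\ge1}\mathbb E[X_{t+j}\mid\mathcal F_t],\qquad D_t=X_t+h_t-h_{t-1}=\sum_{j\ge0}\mathcal P_tX_{t+j}.$$

The vector $X_j^j$ is centered and independent of $\mathcal F_0$, so $\|\mathbb E[X_j\mid\mathcal F_0]\|_p\le j^{-\alpha}$. Thus $\|h_t\|_p\le C$, and

$$\Big\|\max_{k\le n}\Big|\sum_{t\le k}(X_t-D_t)\Big|\,\Big\|_2\le2\Big\|\max_{0\le t\le n}|h_t|\Big\|_p\le Cn^{1/p}\le Cr.\tag{2}$$

The $D_t$ are stationary martingale differences. Their covariance is $\Gamma$, since both operators equal $\lim_k k^{-1}\operatorname{Cov}(X_1+\dots+X_k)$.

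For $k\ge1$, define $h_t^k$ and $D_t^k$ in the same way from $(X_t^k)$. Conditional expectations given sets of innovations commute, so $\|\mathbb E[X_j^k\mid\mathcal F_0]\|_p\le j^{-\alpha}$. Hence $\|h_t^k\|_p\le C$, and $D_0^k\to D_0$ in $L^2$ by dominated convergence. The vector $D_t^k$ depends only on $\epsilon_{t-k+1},\dots,\epsilon_t$.

Introduce the layers $Y_t^0=X_t^1$ and $Y_t^\ell=X_t^{2^\ell}-X_t^{2^{\ell-1}}$ for $\ell\ge1$. They satisfy $\|Y_t^\ell\|_p\le C2^{-\alpha\ell}$. By stationarity and orthogonality, $\sum_j\|\mathcal P_0Y_j^\ell\|_2^2=\|Y_0^\ell\|_2^2$. Cauchy–Schwarz therefore gives

$$\big\|D_0^{2^\ell}-D_0^{2^{\ell-1}}\big\|_2=\Big\|\sum_{j=0}^{2^\ell-1}\mathcal P_0Y_j^\ell\Big\|_2\le2^{\ell/2}\|Y_0^\ell\|_2\le C2^{(1/2-\alpha)\ell}.$$

Summing over $2^\ell>m$ and using $p\le4\alpha$, we get

$$\sqrt n\,\|D_0-D_0^m\|_2\le C\sqrt n\,M^{1-2\alpha}\le Cr.\tag{3}$$

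**Step 2: blocks are nearly bounded.** Let $B^*=\max_{k\le m}|\sum_{t=1}^kD_t^m|$. We claim that, for some $R\le CLM$,

$$\|(B^*-R)_+\|_2\le C\delta.\tag{4}$$

Call a random variable $T\ge0$ *$a$-good* if $T\le T'+T''$ for some $T',T''\ge0$ satisfying

$$\|T'\|_q\le aqM\ \text{ for all }q\ge2,\qquad\|T''\|_2\le a\delta .$$

The sum of an $a$-good and an $a'$-good variable is $(a+a')$-good.

Consider at most $2m$ vectors $\xi_i$ with $\|\xi_i\|_p\le\sigma$. They satisfy $\mathbb E|\xi_i|^21\{|\xi_i|>\sigma M\}\le\sigma^2M^{2-p}$. This has two consequences.

(i) The variable $\max_i|\xi_i|$ is $C\sigma$-good, because it is at most $\sigma M+(\sum_i|\xi_i|^21\{|\xi_i|>\sigma M\})^{1/2}$.

(ii) If the $\xi_i$ are independent and centered, then $\max_k|\sum_{i\le k}\xi_i|$ is $C\sigma$-good. To see this, split each $\xi_i$ according to whether $|\xi_i|\le\sigma M$, and center both parts. Apply (P) to the bounded parts, using $m\le M^2$. Apply Doob's inequality to the other parts.

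Now fix $\ell$ with $2^\ell\le m$, and cut $\{1,\dots,m\}$ into consecutive intervals $I$ of length $2^\ell$. For each such interval,

$$\Big\|\sum_{t\in I}|Y_t^\ell|\Big\|_p\le C2^{(1-\alpha)\ell}.$$

The sums $\sum_{t\in I}Y_t^\ell$ over alternate intervals are independent and centered. Apply (ii) to the two alternating families, and apply (i) to control the final incomplete interval. This shows that $\max_{k\le m}|\sum_{t\le k}Y_t^\ell|$ is $C2^{(1-\alpha)\ell}$-good.

These constants are summable in $\ell$ because $\alpha>1$. Also, $\max_{0\le t\le m}|h_t^m|$ is $C$-good by (i). Since

$$\sum_{t=1}^kD_t^m=\sum_{\ell:\,2^\ell\le m}\ \sum_{t=1}^kY_t^\ell+h_k^m-h_0^m,$$

the variable $B^*$ is $a$-good for a constant $a$.

Let $B^*\le T'+T''$ be the corresponding decomposition. Take $q=2L$ and $R=eaqM$. Using $M^p\le n$, we find

$$\mathbb E(T'-R)_+^2\le R^{2-q}\,\mathbb E(T')^q\le R^2e^{-q}\le CM^2/n\le C\delta^2 .$$

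This proves (4).

**Step 3: coupling the blocks.** Let $J=\lfloor n/m\rfloor$. Let $\pi$ be the nearest-point map onto the ball of radius $R$ about the origin. For $2\le j\le J$ put

$$B_j=\sum_{t=(j-1)m+1}^{jm}D_t^m,\qquad\bar B_j=\pi(B_j)-\mathbb E\pi(B_j).$$

Then $|\bar B_j|\le2R$, and $\|B_j-\bar B_j\|_2\le C\delta$ by (4). Both vectors are functions of $(\eta_{j-1},\eta_j)$, where $\eta_j=(\epsilon_{(j-1)m+1},\dots,\epsilon_{jm})$.

Let $P$ be the projection onto the first $d$ eigenvectors of $\Gamma$, with $P=I$ if $\dim H<d$. Theorem 4(b) gives a Gaussian copy $(N_j)$ of $(P\bar B_j)$ such that

$$\Big\|\max_{i\le J}\Big|\sum_{j=2}^i(P\bar B_j-N_j)\Big|\,\Big\|_2\le C\sqrt d\,RL^3\le CL^4r.\tag{5}$$

By (T), extend $(N_j)$ to a Gaussian copy $(Z_t,Z_t^m,N_j)$ of the whole family $(D_t,D_t^m,P\bar B_j)$, with $1\le t\le n$ and $2\le j\le J$. The $D_t$ are uncorrelated, so the $Z_t$ are i.i.d. $N(0,\Gamma)$.

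**Step 4: the remainders.** For $k\le n$, put $i=\lfloor k/m\rfloor$ and $E_k=\sum_{t\le k}D_t^m-\sum_{j=2}^iB_j$. Then

$$\sum_{t\le k}D_t-\sum_{j=2}^iP\bar B_j=\sum_{t\le k}(I-P)D_t+\sum_{t\le k}P(D_t-D_t^m)+\sum_{j=2}^iP(B_j-\bar B_j)+PE_k.\tag{6}$$

We bound the $L^2$ norm of the maximum over $k$ of each term on the right.

1. By Doob's inequality, the first term contributes at most $2(n\sum_{j>d}\lambda_j)^{1/2}$.
2. By Doob's inequality and (3), the second contributes at most $Cr$.
3. The third splits by parity into two sums of independent centered vectors. It contributes at most $C\sqrt J\,\delta\le Cr$.
4. The vector $E_k$ consists of at most two initial segments of blocks. Hence $\max_k|E_k|$ is at most twice the maximum of $J+1$ variables distributed as $B^*$. By (4), the fourth term contributes at most $2R+C\sqrt{J+1}\,\delta\le CLr$.

Identity (6) also holds for the Gaussian copy. The first three bounds are unchanged, because second moments agree and uncorrelated jointly Gaussian vectors are independent. The Gaussian counterpart of $PE_k$ has second moment at most $Cm$, and hence $L^q$ norm at most $C\sqrt{qm}$. By (M), its maximum over $k$ has $L^2$ norm at most $CL\sqrt m\le CLr$.

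Combining these estimates with (2) and (5) gives

$$\|\Delta_n\|_2\le CL^4r+4\Big(n\sum_{j>d}\lambda_j\Big)^{1/2}.$$

Choosing the best $d$ proves the first assertion.

**Step 5: the almost sure statement.** The vectors $\bar B_2,\dots,\bar B_J$ depend only on $\epsilon_1,\dots,\epsilon_n$. By (T), we may therefore take $Z_1,\dots,Z_n$ to be functions of these innovations and of fresh uniform variables.

Perform the construction separately on each time interval $[2^s,2^{s+1})$, $s\ge0$, using independent uniform variables. The resulting $Z_t$ form one i.i.d. sequence. For $s\ge1$, the maximal error accumulated within the $s$th interval has $L^2$ norm $O(s^42^{s\kappa})$. By Chebyshev's inequality and Borel–Cantelli, this error is $o(s^52^{s\kappa})$ almost surely. Summing over $s\le\log_2n$ completes the proof. $\square$

## 5. Lower bounds and the cross-covariance operator

Let $(e_j)$ be an orthonormal sequence in $H$. As in [10], we use a lattice obstruction. The improvement comes from taking the lattice spacing as large as the moment condition allows.

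**Proof of Theorem 2(a).** The function $\Phi(M)=\sum_j\min(n\lambda_j,M^2)$ is continuous. It satisfies $\Phi(1)\le n$ and $\Phi(n^{1/p})\ge n^{2/p}$. Hence there is $M\in[1,n^{1/p}]$ with

$$\Phi(M)=nM^{2-p}.$$

Put $d=\lfloor nM^{-p}\rfloor\in[1,n]$. At most $d$ indices satisfy $n\lambda_j\ge M^2$, so $n\sum_{j>d}\lambda_j\le\Phi(M)$. Also $n^{2/p}d^{1-2/p}\le\Phi(M)$. Thus $\rho_n\le2\sqrt{\Phi(M)}$.

Let $\lambda_j'=\min(\lambda_j,M^2/n)$. Let $X_t$ take each of the values $\pm Me_j$ with probability $\lambda_j'/(2M^2)$, and let it be zero otherwise. These probabilities sum to $M^{-p}\le1$. We have $\mathbb E|X_t|^p=1$, and the covariance eigenvalues are the $\lambda_j'$.

Every coordinate of $\sum_{t\le n}X_t$ lies in $M\mathbb Z$. The $j$th coordinate of $\sum_{t\le n}Z_t$ is $\sqrt{n\lambda_j'}\,g_j$, where $g_j$ is standard normal and $\sqrt{n\lambda_j'}\le M$. Under any coupling, therefore,

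$$\Delta_n\ge\Big(\sum_jn\lambda_j'\,g_j^2\,1\{|g_j|\le\tfrac12\}\Big)^{1/2}.$$

Jensen's inequality for the $\ell^2$ norm gives

$$\mathbb E\Delta_n\ge\sqrt{\Phi(M)}\;\mathbb E\big[|g_1|1\{|g_1|\le\tfrac12\}\big]\ge c\rho_n.\qquad\square$$

The same example works in $\mathbb R^d$ for every $d\le n$. Take $M=(n/d)^{1/p}$ and $\lambda'_j=M^2/n$ for $j\le d$. Then $\mathbb E\Delta_n\ge c\sqrt n\,(d/n)^{1/2-1/p}$, so the finite-dimensional form of Theorem 1 is also sharp up to logarithms.

**Proof of Theorem 2(b).** Put

$$\lambda_j=c_0j^{-b},\qquad M_j=\big(j^{b-1}/\log^2(j+1)\big)^{1/(p-2)}.$$

Let $X_t$ take each of the values $\pm M_je_j$ with probability $\lambda_j/(2M_j^2)$, and let it be zero otherwise. For small $c_0$ this defines a law, and

$$\mathbb E|X_t|^p=c_0\sum_j\frac1{j\log^2(j+1)}\le1.$$

Let $d=\lceil n^{(p-2)/(bp-2)}\rceil$. Uniformly for $d<j\le2d$, both $M_j^2$ and $n\lambda_j$ equal $n^{(2b-2)/(bp-2)+o(1)}$.

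The $j$th coordinate of $\sum_{t\le n}X_t$ lies in $M_j\mathbb Z$. With probability at least $1/2$, the $j$th coordinate of $\sum_{t\le n}Z_t$ is at distance at least $c\min(M_j,\sqrt{n\lambda_j})$ from this lattice. The Gaussian coordinates are independent. So, with probability tending to one, this happens for at least $d/4$ of these indices. On that event,

$$\Delta_n^2\ge d\,n^{(2b-2)/(bp-2)-o(1)}\ge n^{2\kappa-o(1)}.\qquad\square$$

**Proof of Corollary 3.** We may assume that $U_t$ and $V_t$ are centered. By Cauchy–Schwarz, $\|\xi_t-U_t^m\otimes V_t^m\|_p\le Cm^{-\alpha}$. Conditional expectation is a contraction, so $\|\xi_t-\xi_t^m\|_p\le2Cm^{-\alpha}$. Thus Theorem 1 applies to a constant multiple of $\xi_t-\mathbb E\xi_0$.

By Step 1 of Section 4 and Doob's inequality, the maximal partial sums of $U_t$ and $V_t$ are $O_P(\sqrt n)$. Centering at the sample means therefore changes $\sum_{t\le k}\xi_t$ by $O_P(1)$, uniformly in $k\le n$. Interpolating the Gaussian walk to a Brownian motion costs $O_P(L)$, by (M). Dividing by $\sqrt n$ gives the upper bound.

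For optimality, take $X_t$ from Theorem 2, independent random signs $s_t$, and a fixed unit vector $f$. Put

$$U_t=s_tX_t/|X_t|^{1/2},\qquad V_t=s_t|X_t|^{1/2}f,$$

with $U_t=0$ when $X_t=0$. These pairs are i.i.d. and centered, their $2p$th moments are at most one, and $\xi_t=X_t\otimes f$. The lower bounds of Theorem 2 therefore apply. $\square$

## 6. Proof of Theorem 5

Write each coordinate of $U_i$ as its quantile function applied to a uniform variable, randomizing at atoms. This reduces the problem to a law on $(0,1]^d$ with uniform marginals. In that case

$$\mathbb E(\beta_i(x)-\beta_i(y))^2\le\sum_j|x_j-y_j|,$$

so $\beta_i$ has a continuous version.

Let $\ell=\lceil\log_2n\rceil$ and $N=2^\ell$. Using the vectors from (1), define

$$\psi(v)=a_{\lceil Nv_1\rceil}\otimes\dots\otimes a_{\lceil Nv_d\rceil}.$$

For a grid point $x=(k_1,\dots,k_d)/N$ with $1\le k_j\le N$, put $u_x=c_{k_1}\otimes\dots\otimes c_{k_d}$. Then

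$$\langle\psi(v),u_x\rangle=1\{v\le x\},\qquad|\psi(v)|,\ |u_x|\le(\ell+1)^{d/2}.$$

Apply Theorem 4(b), after rescaling, to $X_i=\psi(U_i)-\mathbb E\psi(U_i)$. The processes $x\mapsto\langle Z_i,u_x\rangle$ have the joint law required of the $\beta_i$ on the grid. Extend them to all $x$ by (T).

For each $k$ and each grid point, the error has $L^q$ norm at most $C_dqL^{d+2}$. There are $nN^d$ such pairs, so (M) gives the asserted bound on the grid.

It remains to round each $x$ up to the grid. This affects three terms.

* The term $kF(x)$ changes by at most $nd/N\le d$.
* The empirical count changes by at most $d$ times the largest number of observations in a slab $\{v:(i-1)/N<v_j\le i/N\}$. Each of these $dN$ counts is binomial with mean at most one, and so has $L^q$ norm at most $Cq$.
* By Dudley's entropy bound and Gaussian concentration, the oscillation of $\sum_{i\le k}\beta_i$ over one cell has $L^q$ norm at most $C_d\sqrt{qk/N}\le C_d\sqrt q$.

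By (M), the total rounding error has $L^q$ norm at most $C_d(q+L)$. This proves the sequential bound. For $k=n$ alone, use Theorem 4(a) in place of Theorem 4(b), which saves one factor of $L$. $\square$
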